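# Which conjugacy classes represent a Weyl group element?

Claude

*Autonomous unpublished manuscript*

## Nonemptiness and dimension of Lusztig varieties

**Abstract.** Let $G$ be a connected reductive group over an algebraically closed field of any characteristic. For every conjugacy class $C$ and every Weyl group element $w$, we determine whether $C$ meets $BwB$ and compute the dimension of the intersection. The answer compares the Springer-type representation attached to $C$ with the derivatives of explicit polynomials attached to $w$. The proof makes no case distinctions. Combined with results of Lusztig, the theorem shows that two classes meet the same Bruhat cells if and only if they lie in the same Lusztig stratum.

## 1. Introduction

Fix a Borel subgroup $B=TU$ of $G$, and let $W$ be the Weyl group and $\mathcal B=G/B$. An element $w\in W$ is *elliptic* if it has no eigenvalue $1$ in the reflection representation. Call $w$ *minimal* if it has minimal length in its conjugacy class.

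An element of $G$ can represent $w$ through $W=N_G(T)/T$ or through $W=B\backslash G/B$. In the first sense, an elliptic element is represented by a single conjugacy class. Zaremsky [Z] found the order of these representatives case by case and suggested that a classification-free method might exist. Adams–He [AH] and Adams–He–Nie [AHN] continued this work, and the latter paper computes the class by a uniform algorithm.

We treat the second sense.

> **Problem.** Which conjugacy classes $C$ meet $BwB$, and what is $\dim(C\cap BwB)$?

Equivalently, for $g\in C$ one asks for the nonemptiness and dimension of the Lusztig variety
$$X_w(g)=\{xB\in\mathcal B: x^{-1}gx\in BwB\}.$$
Write $G_w$ for the union of the classes that meet $BwB$.

### Previous results

* Steinberg [St] treated Coxeter elements. Kawanaka [Ka] showed that the regular unipotent class meets every cell.
* Ellers and Gordeev [EG1, EG2] studied the general nonemptiness problem and solved it for $GL_n$ and $SL_n$.
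* Carnovale [C1, C2] studied spherical classes. Chan–Lu–To [CLT] treated the cells $BwB^-$.
* For minimal $w$, Lusztig [L2, L3] proved that $G_w$ contains a unique smallest *unipotent* class. The proof is case by case. For exceptional groups it evaluates a point-counting formula by computer.
* Lusztig partitioned $G$ into strata. He stated that, for minimal $w$, the classes of *smallest dimension* in $G_w$ form one stratum [L4, 5.2]. The proof there covers the exceptional groups and is announced for the classical ones.
* Over $\mathbb C$, Jakob–Yun [JY] and Kamgarpour–Whitbread [KW] solved the isoclinic Deligne–Simpson problem. This is the corresponding nonemptiness problem for periodic braids, and it covers minimal *regular* elliptic $w$.

To my knowledge, no general criterion or dimension formula was known.

### The invariants

Let $g\in C$ and $d_C=\dim X_1(g)$. The image of $H_{2d_C}(X_1(g))$ in $H_{2d_C}(\mathcal B)$ is an irreducible $W$-module $E_C$ [L4, 2.2]. For unipotent $C$ it is the Springer representation of $C$ with the trivial local system. The *strata* of $G$ are the fibres of the map $g\mapsto E_C$.

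Now let $w$ be minimal, with reduced word $s_1\cdots s_\ell$ and corresponding simple roots $\alpha_1,\dots,\alpha_\ell$. Let $J$ be the set of these roots, $V_J$ their rational span, and $W_J$ the parabolic subgroup they define. Choose $\lambda\in\mathbb ZJ$ strictly dominant for $J$ and *generic*: no $W_J$-conjugate of $\lambda$ has a zero coordinate in the basis $J$. Put
$$c_w=\sum_{\substack{\epsilon\in\{0,1\}^\ell\\ s_1^{\epsilon_1}\cdots s_\ell^{\epsilon_\ell}=1}}\ \prod_{i=1}^{\ell}\frac1{s_1^{\epsilon_1}\cdots s_i^{\epsilon_i}(\alpha_i)} .$$
We show in §4 that there is a compactly supported measure $m_w$ on $V_J\otimes\mathbb R$ with Laplace transform
$$\int e^{\mu}\,dm_w(\mu)=\sum_{v\in W_J}v\big(c_w\,e^{\lambda}\big).\tag{1}$$
Near $0$ its density is a nonzero $W_J$-invariant polynomial $P_w$. For $w=1$ we set $P_w=1$.

Let $A_w^j$ be the $W_J$-module spanned by the partial derivatives of $P_w$ of order $j$. For a $W$-module $E$, define
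$$\delta_w(E)=\min\{\,j\ge0:\operatorname{Hom}_{W_J}(E,A_w^j)\neq0\,\}\in\mathbb N\cup\{\infty\}.$$

Suppose $w$ is not minimal. By [GP, 3.2.9], proved uniformly in [HN], length-preserving conjugations by simple reflections lead from $w$ to some $w'$ with $\ell(sw's)=\ell(w)-2$ for a simple reflection $s$. Define recursively
$$\delta_w=\min(\delta_{sw's}+1,\ \delta_{sw'}).\tag{2}$$
The definition of $\delta_w$ involves only the root system.

### New results

**Theorem A.** *Let $C$ be any conjugacy class of $G$, let $g\in C$, and let $w\in W$. Then*
$$C\cap BwB\neq\emptyset\iff\delta_w(E_C)<\infty .$$
*In that case*
$$\dim X_w(g)=\ell(w)+d_C-\delta_w(E_C),\qquad \dim(C\cap BwB)=\ell(w)+\tfrac12\dim C-\delta_w(E_C).$$
*Moreover, $G_w$ is open in $G$.*

In particular, $\delta_w(E_C)$ does not depend on the choices made. Nonemptiness and dimension are constant on strata and independent of the characteristic.

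Lusztig's results on unipotent classes then extend to all classes. For almost simple $G$, the strata $G_E$ are indexed by a set $\mathcal E\subset\operatorname{Irr}W$. This set carries a partial order and a surjection $\Phi:W\to\mathcal E$, both recalled in §8.

**Theorem B.** *Let $G$ be almost simple.*

1. *For minimal $w$ we have $G_w=\bigcup_{E\ge\Phi(w)}G_E$.*
2. *A class $C'$ meets every Bruhat cell met by $C$ if and only if $E_C\le E_{C'}$.*
3. *Two classes meet the same Bruhat cells if and only if they lie in the same stratum.*

Part 1 contains [L4, 5.2], including the classical case.

The main step concerns elliptic minimal $w$. We show that all pairs $(g,x)$ with $x\in X_w(g)$ are GIT-stable, and that stability forces transversality. The problem then becomes one about intersection numbers in a flat projective family over $T$. These numbers can be computed at a regular semisimple element.

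## 2. Conventions and standard facts

Passing to the adjoint group changes neither $X_w(g)$ nor $E_C$, so we assume $G$ is adjoint, of rank $r$. Put $N=\dim U$, $V=X^*(T)\otimes\mathbb Q$ and $S=\operatorname{Sym}V$. Fix a $W$-invariant inner product on $V$. An element $f\in S$ acts on polynomial functions on $V$ as a constant-coefficient differential operator $\partial_f$.

Chow groups have rational coefficients, and cohomology is $l$-adic. We identify $H_T^*(\mathrm{pt})$ with $S$, suppressing extension of scalars. For $t\in T$, the coset $tU$ is $T$-equivariantly a vector space. A closed $T$-stable subvariety $\mathcal V\subset tU$ of codimension $j$ therefore has an equivariant class $p_{\mathcal V}\in S^j$.

We use the following facts, valid in every characteristic.

**(F1)** Each fibre of $\chi:G\to T/W$ is a finite union of classes, and $\dim C=2(N-d_C)$. If $t\in T$ and $\chi(t)=\chi(C)$, then $C\cap tU$ is nonempty, of pure codimension $d_C$ in $tU$. See [Sp].

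**(F2)** Let $LU_Q$ be a parabolic subgroup with Levi factor $L$, let $D$ be a class of $L$, and let $l\in D$. Then
$$\dim(C\cap lU_Q)\le\tfrac12(\dim C-\dim D).$$
See [L1, 1.2].

**(F3)** Suppose $G$ acts properly on $Y$ with geometric quotient $M$. Then $H^*_G(Y)=H^*(M)$. The equivariant Chow groups of $Y$ are identified with the Chow groups of $M$, compatibly with Chern classes. Invariant subvarieties correspond to positive multiples of their images. See [EdG, §4] for the Chow groups.

Counting the pairs $(g,x)$ with $g\in C$ and $x\in X_w(g)$ in two ways gives
$$\dim(C\cap BwB)=\dim X_w(g)+\dim C-N.\tag{3}$$
So the two dimension formulas in Theorem A are equivalent.

## 3. Elliptic elements and stability

In §§3–4, $w$ is elliptic and minimal, of length $\ell$. Thus $J$ consists of all simple roots.

The first lemma is a $q=1$ analogue of the inequality in the affineness criterion of [DL, 9.7]. Its proof is a discrete form of Rolle's theorem.

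**Lemma 1.** *Let $\lambda$ be dominant and $\nu=(1-w)^{-1}\lambda$. Then $(\nu,\beta)\ge0$ for every root $\beta>0$ with $w\beta<0$.*

*Proof.* By continuity we may assume that $\lambda$ and $\nu$ are regular. For regular $x$, let $n(x)$ be the number of roots $\alpha$ with $(x,\alpha)>0>(x,w\alpha)$. If $v^{-1}x$ is dominant, then $n(x)=\ell(v^{-1}wv)$. Minimality of $w$ gives $n(\lambda)\le n(\nu)$.

Consider the function $a(\alpha)=(\nu,\alpha)$ on the cyclically ordered $w$-orbits of roots. We have
$$(\lambda,\alpha)=a(\alpha)-a(w^{-1}\alpha).$$
So neighbouring values of $a$ are distinct, and the local maxima of $a$ are exactly the roots $\beta>0$ with $w\beta<0$. There are $n(\lambda)$ of them.

Each of the $n(\nu)$ roots with $a(\alpha)>0>a(w\alpha)$ ends a maximal run of positive values. Each such run contains a positive local maximum. Since $n(\lambda)\le n(\nu)$, every local maximum is positive. ∎

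Let $\mathcal L_\nu$ be the line bundle on $\mathcal B$ associated with the character $-\nu$ of $B$. It is ample when $\nu$ is strictly dominant. Let $G$ act on $G\times\mathcal B$ by conjugation and translation, linearized by $\mathcal L_\lambda$ with $\lambda$ as in §1.

For a cocharacter $y$ of $G$, let $Q(y)$ be the parabolic subgroup of those $g$ for which $\lim_{a\to0}y(a)gy(a)^{-1}$ exists. Write $y=hy_0h^{-1}$ with $y_0\in X_*(T)$. For $x\in hQ(y_0)vB/B$, put
$$z(x,y)=v^{-1}y_0 .$$
The Hilbert–Mumford criterion holds for varieties projective over an affine variety [GHH]. It says that $(g,x)$ is semistable if and only if
$$\langle\lambda,z(x,y)\rangle\le0\quad\text{for all nontrivial $y$ with } g\in Q(y).\tag{4}$$
The pair is stable if and only if all these inequalities are strict.

Take $y_0$ dominant and expand it in fundamental coweights. This shows that it suffices to test (4) on conjugates of fundamental coweights. For these the pairing is nonzero, because $\lambda$ is generic. Hence semistability and stability agree. Let $\mathcal S\subset G\times\mathcal B$ be the stable locus.

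**Lemma 2.** *If $x\in X_w(g)$, then $(g,x)\in\mathcal S$.*

*Proof.* Suppose $g\in Q(y)$. After conjugating, we may assume $y\in X_*(T)$. Choose flags $x=x_0,x_1,\dots,x_\ell=gx$ with $x_{i-1},x_i$ in relative position $s_i$. Put $z_i=z(x_i,y)$. Since $g\in Q(y)$, we have $z_\ell=z_0$.

The set $Q(y)vBs_iB$ is contained in $Q(y)vs_iB\cup Q(y)vB$. It equals the first of these double cosets when $\langle v\alpha_i,y\rangle\ge0$. So either $z_i=s_iz_{i-1}$, or else $z_i=z_{i-1}$ and $\langle\alpha_i,z_{i-1}\rangle<0$. In both cases
$$z_i=s_iz_{i-1}-b_i\alpha_i^\vee\quad\text{with } b_i\ge0 .$$
Iterating gives
$$(1-w^{-1})z_0=-\sum_i b_i\beta_i^\vee,\qquad \beta_i=s_\ell\cdots s_{i+1}\alpha_i .$$
Each $\beta_i$ is positive, and $w\beta_i<0$. By Lemma 1,
$$\langle\lambda,z_0\rangle=\langle\nu,(1-w^{-1})z_0\rangle=-\sum_ib_i\langle\nu,\beta_i^\vee\rangle\le0 .\qquad∎$$

**Lemma 3.** *If $(h,B)\in\mathcal S$, then $(1-\operatorname{Ad}h^{-1})\mathfrak g+\mathfrak b=\mathfrak g$.*

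*Proof.* Otherwise $h$ fixes a nonzero vector $\xi\in\mathfrak b^\perp\subset\mathfrak g^*$. The weights of $\mathfrak b^\perp$ are the positive roots, so $0\in\overline{G\xi}$.

By Kempf's theorem [Ke], there is a parabolic subgroup $Q$ containing the stabilizer of $\xi$, with the following property. Each maximal torus of $Q$ has a cocharacter $y$ such that $Q=Q(y)$ and $y$ is a positive multiple of the point nearest $0$ in the convex hull of the weights of $\xi$.

Choose this torus in $Q\cap B$. After conjugating by $B$, we may assume it is $T$. Then $y$ is a nonzero nonnegative combination of positive coroots. Thus $h\in Q(y)$ and $\langle\lambda,z(B,y)\rangle=\langle\lambda,y\rangle>0$. This contradicts (4). ∎

Define
$$Y=\{(g,xB)\in\mathcal S: x^{-1}gx\in\overline{BwB}\}.$$

**Proposition 4.** *The projection $Y\to G$ is flat, with normal fibres of pure dimension $\ell$. The variety $X_w(g)$ is open and dense in the fibre over $g$. In particular, the image of $Y$ is $G_w$, and $G_w$ is open.*

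*Proof.* Let $\mathcal S'=\{(g,x,b)\in G\times G\times B:(g,xB)\in\mathcal S\}$. The map $\mathcal S'\to\mathcal S$ is smooth and surjective. By Lemma 3 applied to $h=x^{-1}gx$, the map
$$\Psi:\mathcal S'\to G\times G,\qquad (g,x,b)\mapsto(g,\,x^{-1}gxb)$$
has surjective differential. So $\Psi$ is smooth.

The preimage of $Y$ in $\mathcal S'$ is $\Psi^{-1}(G\times\overline{BwB})$. The variety $\overline{BwB}$ is normal, has codimension $N-\ell$ in $G$, and contains $BwB$ as a dense open subset. This gives the assertions about flatness, normality, dimension and density. By Lemma 2, the fibre over $g$ contains all of $X_w(g)$. ∎

## 4. Intersection numbers

The following is the central statement of the paper.

**Proposition 5.** *The measure $m_w$ and the polynomial $P_w\ne0$ exist, and $\deg P_w\le \ell-r$. For every $t\in T$:*

(a) *If $f\in S^j$ restricts to zero in $H_T^*(tU\cap G_w)$, then $\partial_fP_w=0$.*

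(b) *If $\mathcal V\subset tU$ is closed, irreducible and $B$-stable, and meets $G_w$, then $\partial_{p_{\mathcal V}}P_w\neq0$.*

*Proof.* **Step 1: a projective family.** Let $\tilde G=\{(g,x')\in G\times\mathcal B:gx'=x'\}$. The usual map $\tilde G\to T$ is smooth, with fibres $\tilde G_t=G\times^BtU$. Put $\tilde Y=Y\times_G\tilde G$. It is closed in $\mathcal S\times\mathcal B$. By Proposition 4 it is flat over $\tilde G$, and its fibres $\tilde Y_t$ over $T$ are normal.

Linearize $G\times\mathcal B\times\mathcal B$ by $\mathcal L_{k\lambda}\boxtimes\mathcal L_\nu$, with $\nu$ strictly dominant. The numerical criterion can again be tested on conjugates of fundamental coweights, so it involves only finitely many numbers. For $k\gg0$ their signs are determined by the $\lambda$-term. Hence the stable and semistable loci both equal $\mathcal S\times\mathcal B$.

By geometric invariant theory [MFK], $G$ acts properly on $\tilde Y$. Each closed invariant subvariety of $\tilde Y$ has a geometric quotient that is projective over $G/\!/G=T/W$. Powers of the above line bundles descend to relatively ample bundles on these quotients.

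In particular, $M_t=\tilde Y_t/G$ is projective, of pure dimension $n=\ell-r$. On each quotient we have the following rational Cartier classes:

* $\eta$, from $\mathcal L_\lambda$ on the first flag;
* $c(\mu)$ for $\mu\in V$, from $\mathcal L_{-\mu}$ on the second flag.

Extend $c$ multiplicatively to $S$. If $\rho$ is the half-sum of the positive roots, then $\eta+c(-\varepsilon\rho)$ is ample on $M_t$ for small rational $\varepsilon>0$.

**Step 2: a regular fibre.** Let $t'\in T$ be regular, and put
$$X=\{xB:x^{-1}t'x\in\overline{BwB}\}.$$
The map $u\mapsto u^{-1}t'ut'^{-1}$ is a $T$-equivariant automorphism of the variety $U^-$. It identifies $X\cap U^-B/B$ with the corresponding open subset of the Schubert variety $\overline{BwB}/B$ (compare [BHL]). Applying this to $v^{-1}t'v$ gives the same description of the chart $X\cap vU^-B/B$, with the $T$-action twisted by $v$.

These charts cover $X$ and are irreducible and normal. Every simple reflection $s$ satisfies $s\le w$, so $X$ contains the $T$-stable line joining $vB$ and $vsB$. Hence the charts of $v$ and $vs$ overlap. It follows that $X$ is irreducible and normal, of dimension $\ell$, and that $X_w(t')\ne\emptyset$.

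Let $m_w$ be the Duistermaat–Heckman measure
$$m_w=\lim_{k\to\infty}k^{-\ell}\sum_\nu\dim\big(H^0(X,\mathcal L_{k\lambda})^*\big)_\nu\;\mathrm{Dirac}_{\nu/k}.$$
By localization, its Laplace transform is the sum over $v\in W$ of $e^{v\lambda}$ times the equivariant multiplicity of $X$ at $vB$. Here a smooth point with tangent weights $-\gamma_i$ has multiplicity $1/\prod\gamma_i$. The Bott–Samelson resolution shows that the Schubert variety has multiplicity $c_w$ at $B$ [Br]. So $X$ has multiplicity $v(c_w)$ at $vB$. This proves (1).

A parabolic subgroup containing $t'$ contains $T$. Therefore (4), for the pair $(t',x)$, is the numerical criterion for the action of $T$ on $(X,\mathcal L_\lambda)$. So $X^{ss}=X^s$, and this set is nonempty by Lemma 2. Since $\tilde G_{t'}=G/T$, we get $M_{t'}=X^s/T$.

For small rational $\mu$ and sufficiently divisible $k$, the weight space of weight $k\mu$ above is dual to the space of sections of $k(\eta+c(\mu))$ on $M_{t'}$. The algebraic Duistermaat–Heckman theorem [BP] then says that $m_w$ has density
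$$P_w(\mu)=\kappa\int_{M_{t'}}(\eta+c(\mu))^n$$
near $0$, for a constant $\kappa>0$. This theorem concerns Hilbert functions of finitely generated multigraded domains, so the characteristic plays no role. In particular $P_w(0)>0$ and $\deg P_w\le n$. We normalize Lebesgue measure so that $\kappa$ is rational.

**Step 3: specialization.** Let $\Gamma=\{t\rho^\vee(a):a\in\mathbb G_m\}$. This is a smooth closed curve in $T$ containing $t$ and a regular element $t'$.

The quotient $\mathcal M=\tilde Y|_\Gamma/G$ is projective over $\Gamma$. It is also flat over $\Gamma$, since its affine coordinate rings are subrings of torsion-free $\mathcal O(\Gamma)$-algebras. For $a\in\Gamma$, the natural map $M_a\to\mathcal M_a$ is finite and bijective.

Intersection numbers of line bundles are constant on the fibres of $\mathcal M\to\Gamma$. Hence there is a cycle $\sigma$, a combination of *all* components of $M_t$ with positive rational coefficients, such that
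$$P_w(\mu)=\int_\sigma(\eta+c(\mu))^n .$$
For $f\in S^j$ with $j\le n$, differentiation gives
$$\partial_fP_w(\mu)=\frac{n!}{(n-j)!}\int_\sigma c(f)\,(\eta+c(\mu))^{n-j}.\tag{5}$$

**Step 4: proof of (a).** The case $j>n$ is trivial. By Proposition 4, the map $\tilde Y_t\to\tilde G_t$ has image $G\times^B(tU\cap G_w)$. The $G$-equivariant cohomology of this image is $H_T^*(tU\cap G_w)$. So $c(f)$ vanishes in $H_G^*(\tilde Y_t)=H^*(M_t)$. Now apply (5).

**Step 5: proof of (b).** Let $j$ be the codimension of $\mathcal V$. The flat pullback of $G\times^B\mathcal V$ to $\tilde Y_t$ is an effective invariant cycle of codimension $j$, and it represents $p_{\mathcal V}\cap[\tilde Y_t]$. It is nonzero because $\mathcal V$ meets $G_w$. In particular $j\le n$.

The components of the normal variety $\tilde Y_t$ are disjoint. Applying (F3) to each of them, we see that $c(p_{\mathcal V})\cap\sigma$ is represented by a nonzero effective cycle. This cycle has positive degree with respect to an ample class. So (5), with $f=p_{\mathcal V}$, is positive at $\mu=-\varepsilon\rho$. ∎

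## 5. Springer representations

Write $S[E]$ for the $E$-isotypic component of $S$. Part (a) of the next lemma is the group version of a theorem of Joseph and Hotta; see [Ho].

**Lemma 6.** *Let $C$ be a conjugacy class.*

(a) *If $t\in T$ and $\mathcal V$ is the closure of a component of $C\cap tU$, then $p_{\mathcal V}\in S[E_C]$.*

(b) *The space $S[E_C]$ is spanned by homogeneous elements $f$, each of which restricts to zero in $H_T^*(tU\setminus\overline C)$ for some $t\in T$ depending on $f$.*

*Proof.* Choose $t\in T$ with $\chi(t)=\chi(C)$. Put $H=Z_G(t)^\circ$, $B_H=B\cap H$ and $U_H=U\cap H$. Let $O$ be a unipotent class of $H$ with $tO\subset C$, and put $d=d_C=d_O$.

By [L4, 2.1–2.2], $E_C$ is the truncated induction of the Springer representation $E_O$ of $W_H$. That is, $E_O$ occurs exactly once in $S^d$, and this copy generates a $W$-module isomorphic to $E_C$.

The conjugation map
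$$B\times^{B_H}tU_H\longrightarrow tU\tag{6}$$
is bijective by Jordan decomposition, and it is étale at $(1,t)$. By Zariski's main theorem it is an isomorphism. It identifies $B$-stable subsets of $tU$ with $B_H$-stable subsets of $U_H$, together with their equivariant classes and cohomology.

Let $\pi:H\times^{B_H}U_H\to\mathcal U_H$ be the Springer resolution, and let $K=R\pi_*\mathbb Q_l$. We use three standard properties of the action of $W_H$ on $K$ (see [L1]):

1. It induces the natural action on $H_H^*(\mathcal U_H,K)=S$.
2. The $E_O$-isotypic summand of $K$ is supported on $\overline O$.
3. For $u\in O$, the $Z_H(u)$-invariant part of $H_{2d}(\pi^{-1}(u))$ is $E_O$.

For (a), use (6) to identify $\mathcal V$ with the closure of a component of $O\cap U_H$, for a suitable $O$. Its class lies in the image of the $W_H$-equivariant map
$$H^{2d}_{H,\overline O}(\mathcal U_H,K)\to S^d .$$
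The source is the top equivariant Borel–Moore homology of $\pi^{-1}(\overline O)$. By (F1), classes in the boundary of $O$ do not contribute to it. By property 3, the source is therefore $E_O$. This proves (a).

For (b), property 2 shows that $S[E_O]$ restricts to zero over $\mathcal U_H\setminus\overline O$. By (6), it restricts to zero on $tU\setminus\overline C$.

Let $F\subset S^j$ be a $W$-submodule isomorphic to $E_C$. It contains a nonzero $f\in S[E_O]$, and it is spanned by the elements $vf$ with $v\in W$. The previous paragraph, applied to the $v$-conjugate of $(t,H,O)$, shows that $vf$ has the required property. ∎

## 6. Passing to a Levi subgroup

**Lemma 7.** *Let $\mathbb G_m$ act on an irreducible affine variety $Z$, with fixed locus $Z^0$. For $l\in Z^0$ put*
$$Z_l^\pm=\{z\in Z:\lim_{a\to0}a^{\pm1}z=l\}.$$
*Then $\dim Z\le\dim_lZ^0+\dim Z_l^++\dim Z_l^-$.*

*Proof.* Choose $\dim_lZ^0$ invariant functions on $Z$ that cut out $l$ as an isolated point of $Z^0$. For each sign, choose $\dim Z_l^\pm$ homogeneous functions whose only common zero on the cone $Z_l^\pm$ is $l$. Let $Z'$ be an irreducible component through $l$ of the common zero set of all these functions. It is $\mathbb G_m$-stable.

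The fibre of $Z'\to Z'/\!/\mathbb G_m$ through $l$ is $Z'\cap(Z_l^+\cup Z_l^-)=\{l\}$. So the general fibre is finite, and $\mathbb G_m$ acts trivially on $Z'$. Hence $Z'\subset Z^0$, which forces $Z'=\{l\}$. Krull's height theorem gives the inequality. ∎

Let $Q=LU_Q$ be a standard parabolic subgroup. Choose a central cocharacter $y$ of $L$ with $Q=Q(y)$, acting on $G$ by conjugation. If $Z\subset G$ is closed and $G$-stable, then
$$Z^0=Z\cap L,\qquad Z_l^+=Z\cap lU_Q,\qquad Z_l^-=Z\cap lU_Q^- .$$
The projection $Q\to L$ maps $Z\cap Q$ into $Z\cap L$. The map $\chi$ is constant on $lU_Q$ and on $lU_Q^-$, and each of its fibres meets $L$ in finitely many $L$-classes.

**Lemma 8.** *Let $\Omega\subset L$ be open and stable under conjugation by $L$.*

(a) *Let $D$ be an $L$-class of largest dimension in $\overline C\cap\Omega$, and let $l\in D$. Then $C\cap lU_Q$ is nonempty, of dimension $\frac12(\dim C-\dim D)$.*

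(b) *The union $\Omega^G$ of the $G$-classes that meet $\Omega U_Q$ is open in $G$.*

*Proof.* (a) Apply Lemma 7 to $Z=\overline C$. Here $\dim_lZ^0=\dim D$. By (F2), both $Z_l^+$ and $Z_l^-$ have dimension at most $\frac12(\dim C-\dim D)$. So both have exactly this dimension. By (F2) again, the classes in $\overline C\setminus C$ contribute subsets of smaller dimension.

(b) The set $\Omega^G$ is constructible. Suppose it is not open. Then some irreducible component $Z$ of the closure of its complement meets $\Omega^G$. This component is $G$-stable, and $Z\cap\Omega^G$ is not dense in it.

Since $Z$ meets $\Omega U_Q$, it meets $\Omega$. Let $Z_1$ be a component of $Z\cap L$ that meets $\Omega$. Let $e$ be the largest dimension of a $G$-class in $Z$, and $e_1$ that of an $L$-class in $Z_1$. Then
$$\dim Z=e+\dim\chi(Z),\qquad\dim Z_1=e_1+\dim\chi(Z_1).$$
For general $l\in Z_1$, (F2) gives $\dim Z_l^\pm\le\frac12(e-e_1)$. Lemma 7 now gives
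$$\dim Z\le\dim Z_1+(e-e_1)=e+\dim\chi(Z_1)\le\dim Z .$$

So equality holds throughout. Hence $\chi(Z_1)$ is dense in $\chi(Z)$, and for general $l\in Z_1$ the coset $lU_Q$ meets a class of dimension $e$ in $Z$. These classes lie in $\Omega^G$. Therefore $Z\cap\Omega^G$ has dimension $e+\dim\chi(Z)=\dim Z$, a contradiction. ∎

## 7. Proof of Theorem A

### Minimal elements

Let $w$ be minimal, with $J$ as in §1. Then $w$ is elliptic and minimal in $W_J$ [GP, §3.1]. Let $Q=LU_Q$ be the standard parabolic subgroup of type $J$, and put $B_L=B\cap L=TU_L$. Then
$$BwB=(B_LwB_L)\,U_Q .$$
Propositions 4 and 5 apply to the adjoint group of $L$, whose maximal torus we denote by $\bar T$. In particular $L_w$ is open in $L$. By Lemma 8(b), $G_w=(L_w)^G$ is open.

Define
$$\delta^*=\min\{d_D: D\text{ is an $L$-class in }\overline C\cap L_w\}\in\mathbb N\cup\{\infty\},$$
where $d_D$ is computed in $L$.

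**Step 1: the intersection $C\cap BwB$ is nonempty if and only if $\delta^*<\infty$, and then it has dimension $\ell(w)+\frac12\dim C-\delta^*$.**

The projection to $L$ maps $C\cap BwB$ into $\overline C\cap B_LwB_L$. Let $D$ be a class in $\overline C\cap L_w$. By Proposition 4, (3) and (F1),
$$\dim(D\cap B_LwB_L)=\ell(w)+\tfrac12\dim D-d_D .$$
By (F2), the part of $C\cap BwB$ over $D$ has dimension at most $\ell(w)+\frac12\dim C-d_D$. By Lemma 8(a), it is nonempty and attains this bound when $d_D=\delta^*$. This proves Step 1.

It remains to prove that $\delta^*=\delta_w(E_C)$. Write
$$S=S_J\otimes S',\qquad S_J=\operatorname{Sym}V_J,\qquad S'=\operatorname{Sym}(V^{W_J}).$$
For a $\bar T$-variety $F$ we have $H_T^*(F)=H^*_{\bar T}(F)\otimes S'$, and similarly for Chow groups.

Define a surjective $W_J$-equivariant map $\theta_j:S\to A_w^j\otimes S'$ as follows. For $f\in S_J^i$ and $q\in S'$, put $\theta_j(f\otimes q)=\partial_fP_w\otimes q$ if $i=j$, and $\theta_j(f\otimes q)=0$ otherwise.

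**Step 2: for irreducible $E$, we have $\theta_j(S[E])\ne0$ if and only if $\operatorname{Hom}_{W_J}(E,A_w^j)\neq0$.**

The forward implication holds because $W_J$ acts trivially on $S'$.

For the converse, choose $\zeta\in V^*$ with stabilizer exactly $W_J$. Evaluating $S'$ at $\zeta$ turns $\theta_j$ into a surjection $S\to A_w^j$. This surjection kills $\mathfrak m_\zeta^{j+1}$, where $\mathfrak m_\zeta\subset S$ is the maximal ideal of $\zeta$.

The points $v\zeta$, for $v\in W/W_J$, are distinct. By the Chinese remainder theorem, the induced $W$-map
$$S\to\operatorname{Ind}_{W_J}^WA_w^j$$
is surjective. By Frobenius reciprocity $E$ occurs in the target, so this map is nonzero on $S[E]$. Since $S[E]$ is $W$-stable, $\theta_j(S[E])\neq0$.

**Step 3: $\theta_j(S[E_C])=0$ for $j<\delta^*$.**

Take $f$ and $t$ as in Lemma 6(b), and put $F=tU_L\cap L_w$. Then $f$ restricts to zero on $F\setminus\overline C$. Write the component of $f$ in $S_J^j\otimes S'$ as $\sum f_i\otimes q_i$, with the $q_i$ linearly independent. Each $f_i$ vanishes in $H^{2j}_{\bar T}(F\setminus\overline C)$.

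The variety $F$ is smooth. By (F1), $F\cap\overline C$ has codimension at least $\delta^*>j$ in $F$. So the restriction map
$$H^{2j}_{\bar T}(F)\to H^{2j}_{\bar T}(F\setminus\overline C)$$
is injective, and $f_i$ vanishes on $F$. Proposition 5(a) gives $\partial_{f_i}P_w=0$. Hence $\theta_j(f)=0$.

**Step 4: if $j=\delta^*<\infty$, then $\theta_j(S[E_C])\neq0$.**

Choose $D\subset\overline C\cap L_w$ with $d_D=j$, and $t\in T$ with $D\cap tU_L\neq\emptyset$. Let $\mathcal W$ be the closure of a component of $D\cap tU_L$. It has dimension $\frac12\dim D$ and codimension $j$ in $tU_L$.

By Lemma 8(a), $C\cap tU$ contains an irreducible subset of dimension $\frac12\dim C$ that dominates $\mathcal W$. By (F1), its closure $\mathcal V$ is the closure of a component of $C\cap tU$. So $p_{\mathcal V}\in S[E_C]$ by Lemma 6(a).

Expand the class of $\mathcal V$ in
$$A_*^T(\mathcal W\times U_Q)\cong A^{\bar T}_*(\mathcal W)\otimes S' .$$
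It equals $[\mathcal W]\otimes q$ plus terms whose first factor has smaller dimension. Here $q$ is the class in $U_Q$ of the general fibre of $\mathcal V\to\mathcal W$, equivariant for the centre of $L$.

This fibre is nonempty, and $y$ acts on $U_Q$ with positive weights. So $q(y)$ is the weighted degree of a nonempty cone, which is positive. In particular $q\ne0$.

Push forward to $tU$. The component of $p_{\mathcal V}$ in $S_J^j\otimes S'$ is then $p_{\mathcal W}\otimes q$. By Proposition 5(b),
$$\theta_j(p_{\mathcal V})=\partial_{p_{\mathcal W}}P_w\otimes q\neq0 .$$

Steps 2–4 give $\delta^*=\delta_w(E_C)$. With Step 1, this proves Theorem A for minimal $w$.

### Arbitrary elements

We use the reduction method of [DL, proof of 1.6], with $g$ in place of the Frobenius map. Let $s$ be a simple reflection.

Suppose $\ell(sws)=\ell(w)$ and $sws\ne w$. After possibly exchanging $w$ and $sws$, we have $sw<w$. For $x\in X_w(g)$, let $x_1$ be the unique flag with $(x,x_1)$ in position $s$ and $(x_1,gx)$ in position $sw$. The map $x\mapsto x_1$ is an isomorphism $X_w(g)\cong X_{sws}(g)$.

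Suppose instead that $\ell(sws)=\ell(w)-2$. Each $x\in X_w(g)$ determines a unique sequence $x,x_1,x_2,gx$ with successive positions $s,sws,s$. Consider again the map $x\mapsto x_1$.

* The locus $x_2=gx_1$ maps onto $X_{sws}(g)$, with fibres $\mathbb A^1$.
* Its complement maps onto $X_{sw}(g)$, with fibres $\mathbb A^1\setminus\{0\}$.

Hence $G_w=G_{sws}\cup G_{sw}$. With the convention $\dim\emptyset=-\infty$, we also have
$$\dim X_w(g)=1+\max\big(\dim X_{sws}(g),\ \dim X_{sw}(g)\big).$$
So the quantity $\ell(w)+d_C-\dim X_w(g)$ satisfies the recursion (2). Induction on $\ell(w)$ completes the proof. ∎

## 8. Strata and examples

Let $G$ be almost simple. Let $\mathcal E_p$ be the set of Springer representations $E_C$ of unipotent classes in the group of the same type in characteristic $p$. We use the following results of Lusztig, which rest on the classification.

* In every characteristic the strata are indexed by $\mathcal E=\mathcal E_2\cup\mathcal E_3$, and $\mathcal E_2\cap\mathcal E_3=\mathcal E_0$. The order on $\mathcal E$ is generated by the closure orders on $\mathcal E_2$ and $\mathcal E_3$ [L4, 1.5, 2.4–2.6].
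* For minimal $w$ and each $p$, there is a smallest unipotent class meeting $BwB$ [L3, 1.3]. Denote its representation by $\Phi_p(w)\in\mathcal E_p$.
* At most one of $\Phi_2(w)$ and $\Phi_3(w)$ lies outside $\mathcal E_0$. If one does, it is $\Phi(w)$. Otherwise they agree, and $\Phi(w)$ is their common value. This defines a surjection from the conjugacy classes of $W$ onto $\mathcal E$ [L4, 4.1].

*Proof of Theorem B.* Let $w$ be minimal, and put $\mathcal E(w)=\{E\in\mathcal E:\delta_w(E)<\infty\}$. By Theorem A, in every characteristic $G_w$ is the union of the strata indexed by $\mathcal E(w)$.

Since $G_w$ is open in characteristics $2$ and $3$, the set $\mathcal E(w)$ is closed upwards. It is therefore the set of elements lying above $\Phi_2(w)$ or above $\Phi_3(w)$.

Write $\{p,p'\}=\{2,3\}$ with $\Phi(w)=\Phi_p(w)$ and $\Phi_{p'}(w)\in\mathcal E_0$. Then $\Phi_{p'}(w)\in\mathcal E_p\cap\mathcal E(w)$, so $\Phi_{p'}(w)\ge\Phi_p(w)$. This proves part 1.

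For arbitrary $w$, the set $\mathcal E(w)$ is closed upwards by the same argument. This gives one direction of part 2. For the other direction, choose a minimal $w$ with $\Phi(w)=E_C$ and apply part 1. Part 3 follows from part 2. ∎

**Example 1: Coxeter elements of parabolic subgroups.** Let $w$ be a product of distinct simple reflections. Then $P_w$ is constant, by the degree bound in Proposition 5. So $C$ meets $BwB$ if and only if $E_C$ has a nonzero $W_J$-fixed vector. In that case
$$\dim(C\cap BwB)=|J|+\tfrac12\dim C .$$
When $W_J=W$, this is Steinberg's result that the Coxeter cell meets exactly the regular classes.

For $GL_n$, the module $E_C$ corresponds to the partition formed by the degrees of the invariant factors of $g$. The criterion says that this partition dominates the cycle type of $w$, as found by Ellers and Gordeev.

**Example 2: semisimple classes.** Let $w$ be elliptic and minimal, and let $t\in T$. Apply Proposition 5 to the $U$-conjugacy class of $t$. It shows that the class of $t$ meets $BwB$ if and only if
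$$\Big(\prod_{\alpha>0,\ \alpha(t)=1}\partial_\alpha\Big)P_w\neq0 .$$

**Example 3: type $B_2$.** Take the positive roots $e_1,e_2,e_1\pm e_2$. Let $w=-1$ and $\lambda=(a,b)$ with $a>b>0$. Inverting (1) gives, up to a positive scalar,
$$P_w(x,y)=b(a-b)-\tfrac12(x^2+y^2).$$
So $A_w^0$ and $A_w^2$ are trivial, and $A^1_w$ is the reflection representation. The big cell therefore meets exactly the classes of dimensions $8$ and $6$.
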